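\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathcal M}
\newcommand{\pO}{\partial\Omega}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Dahlberg's theorem for finite elements]{Dahlberg's theorem and the weak maximum principle for finite elements in Lipschitz polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finite element solutions of the Dirichlet problem for the Laplacian satisfy Dahlberg's nontangential estimate in $L^p$, $2\le p\le\infty$, uniformly in the mesh. The domain is any Lipschitz polytope in $\R^n$, the polynomial degree is arbitrary, and the mesh may be quasi-uniform or mildly graded. Neither convexity nor an acute angle condition is assumed. The range of $p$ is sharp. Its endpoint $p=\infty$ is the weak discrete maximum principle, with no logarithmic factor. We also prove a discrete form of the Rellich estimate of Jerison and Kenig.
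\end{abstract}

\maketitle

\section{Introduction}

Harmonic functions in a bounded Lipschitz domain $\Omega\subset\R^n$ are controlled by their boundary values in a scale invariant way. By the work of Dahlberg \cite{D1,D2}, the nontangential maximal function satisfies
\begin{equation}\label{E:D}
\|Nu\|_{L^p(\pO)}\le C\|u\|_{L^p(\pO)},\qquad 2\le p\le\infty .
\end{equation}
Jerison and Kenig \cite{JK} showed that the normal and tangential derivatives of $u$ have comparable norms in $L^2(\pO)$. We ask whether these estimates survive Galerkin discretization, with constants that do not depend on the mesh.

Suppose then that $\Omega$ is a polytope with a simplicial mesh. A continuous piecewise polynomial $u$ of degree $k$ is \emph{discrete harmonic} if
\[
\int_\Omega\nabla u\cdot\nabla v\,dx=0
\]
for all such piecewise polynomials $v$ vanishing on $\pO$. The two classical tools, positivity and the Rellich identity, are both unavailable. The discrete harmonic measure changes sign in general, although it is positive for $k=1$ under angle conditions \cite{CR}. Moreover, a derivative of $u$ is not an admissible test function.

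The case $p=\infty$ of \eqref{E:D} is known as the weak discrete maximum principle. For quasi-uniform meshes it was proved by Schatz \cite{Sc} in plane polygons, and by Leykekhman and Li \cite{LL} in convex polyhedra of $\R^3$. Smooth domains and curvilinear polyhedra with edge openings less than $\pi$ are treated in \cite{SW,LQXY}. These results leave aside nonconvex polyhedra, as well as the graded meshes normally used on them. Best approximation in $W^{1,\infty}$ on mildly graded meshes was obtained in \cite{DLSW} for convex domains.

Finite values of $p$ arise when the boundary data are rough, as in Dirichlet boundary control. Errors in $L^2(\Omega)$ for such data are studied in \cite{Be,ANP}, and discrete normal derivatives in \cite{PW}. We are not aware of earlier nontangential estimates for finite elements.

Our main result (Theorem \ref{T:Main}) establishes \eqref{E:D} for discrete harmonic functions in every Lipschitz polytope, in every dimension and for every degree. We also obtain the Rellich estimate (Theorem \ref{T:Rellich}). The constants depend on the domain only through its Lipschitz character, and in particular not on the number of faces. We allow all shape regular meshes for which
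\begin{equation}\label{E:G}
\diam T'\le\Lambda\diam T+\mu\dist(T,T')\qquad\text{for all simplices }T,T',
\end{equation}
where $\mu$ is small and $\Lambda$ is \emph{arbitrary}. This includes quasi-uniform meshes and the usual algebraic refinements towards vertices, edges or the whole boundary. The range of $p$ cannot be enlarged. We do not know whether the smallness of $\mu$ can be dropped.

There are related uniform results in other settings. Varopoulos \cite{Va} compared random walks with Brownian motion in Lipschitz domains, and Kenig and Shen \cite{KS} proved $L^p$ estimates in periodic homogenization. A general mesh provides neither the positivity of the first setting nor the periodicity of the second.

Our proof splits $u$ into a harmonic function and the Newtonian potential of the Galerkin residual. The residual annihilates affine functions, so it pairs with second derivatives of test functions. It can therefore be estimated by a product of two square functions, in the manner of Dahlberg's bilinear estimate \cite{D4}. The grading condition supplies a small factor, which lets us absorb the error. An absorption of this kind, with a Carleson norm as the small parameter, is used in \cite{DPP} for elliptic and in \cite{DH} for parabolic equations. The local estimates rely on the compactness method of Avellaneda and Lin \cite{AL}. The idea of deducing a maximum principle from $L^2$ theory and boundary decay goes back to Dahlberg and Kenig \cite{DK}.

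Section 2 fixes the notation and lists the published results that we use. Section 3 states the theorems and reduces them to later lemmas. Section 4 contains local estimates. The square function is estimated in Section 5 and the nontangential maximal function in Section 6. Bounded data and the Rellich estimate are treated in Section 7.

\section{Preliminaries}

\subsection{Admissible domains}
Let $n\ge2$. Throughout, $\Omega\subset\R^n$ is a connected open polytope, normalized so that $\diam\Omega=1$. We assume that it has \emph{Lipschitz character} $(L,r_0)$. This means that for each $\xi\in\pO$, in suitable orthonormal coordinates, $\Omega\cap B(\xi,r_0)$ is the part of $B(\xi,r_0)$ above the graph of an $L$-Lipschitz function.

We write $\delta(x)=\dist(x,\pO)$ and $\Delta(\xi,r)=\pO\cap B(\xi,r)$. Surface measure is denoted by $\sigma$. The symbols $\|\cdot\|_p$ and $\langle\cdot,\cdot\rangle$ always refer to $L^p(\pO,\sigma)$, and
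\[
|f|_1=\inf_{c\in\R}\|f-c\|_{W^{1,2}(\pO)}.
\]

\subsection{Finite element spaces}
Let $\T$ be a conforming triangulation of $\overline\Omega$ by closed simplices. We assume that $h_T=\diam T$ is at most $\kappa$ times the inradius of $T$, for every $T\in\T$. Let $V$ be the space of continuous piecewise polynomials of degree at most $k$, where $k\ge1$. Let $V_0=V\cap H^1_0(\Omega)$, and let $V_\partial$ be the space of traces of $V$.

Each $g\in V_\partial$ has a unique discrete harmonic extension $u\in V$. Its \emph{discrete normal derivative} $Dg\in V_\partial$ is defined by
\begin{equation}\label{E:DtN}
\langle Dg,v\rangle=\int_\Omega\nabla u\cdot\nabla v\,dx\qquad\text{for all }v\in V.
\end{equation}
The operator $D$ is symmetric. Its kernel consists of the constants, so its range consists of the elements of $V_\partial$ with mean zero.

A constant is called \emph{structural} if it depends only on $n,k,\kappa,L,r_0$. The symbols $\lesssim$ and $\approx$ involve structural constants, while $\lesssim_\Lambda$ also permits dependence on $\Lambda$.

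We use the following standard facts \cite{BS,SZ}. Let $\omega_T$ be the union of the simplices that touch $T$. These simplices have comparable diameters, the sets $\omega_T$ have bounded overlap, and $\diam\omega_T\le C_1h_T$ with $C_1\ge1$ structural. Norms of polynomials on a simplex are equivalent after scaling. In particular, let $z$ run over the boundary Lagrange nodes and let $h_z$ be the diameter of a simplex containing $z$. Then for $\psi\in V_\partial$,
\begin{equation}\label{E:nodal}
\|\psi\|_2^2\approx\sum_zh_z^{n-1}\psi(z)^2,\qquad |\psi|_1^2\lesssim\sum_zh_z^{n-3}\psi(z)^2 .
\end{equation}

The Lagrange interpolant is denoted by $J$, and the Scott--Zhang projection by $I:H^1(\Omega)\to V$. The restriction of $I\varphi$ to $T$ depends only on $\varphi|_{\omega_T}$, and
\begin{equation}\label{E:SZ}
\|\nabla(\varphi-I\varphi)\|_{L^2(T)}\lesssim\min\big\{\|\nabla\varphi\|_{L^2(\omega_T)},\ h_T\|\nabla^2\varphi\|_{L^2(\omega_T)}\big\}.
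\end{equation}
At a boundary node, $I\varphi$ is a weighted average of $\varphi$ over one boundary face. Thus the trace of $I\varphi$ is $\Pi(\varphi|_{\pO})$, where $\Pi$ is a projection onto $V_\partial$. This projection is bounded on $L^p(\pO)$, $1\le p\le\infty$, and on $W^{1,2}(\pO)$, with structural norms.

\subsection{The grading condition}
\begin{definition}
Let $\Lambda\ge1$ and $\mu\ge0$. The mesh $\T$ is \emph{$(\Lambda,\mu)$-graded} if \eqref{E:G} holds.
\end{definition}

Quasi-uniform meshes are $(\Lambda,0)$-graded. More generally, let $\Sigma\subset\overline\Omega$ be closed, let $0<\gamma\le1$ and $0<\tau<1$, and suppose that $h_T$ is comparable on $T$ to
\[
m(x)=\tau\big(\dist(x,\Sigma)+\tau^{1/\gamma}\big)^{1-\gamma}.
\]
Since $\tau^{1/\gamma}\le m$, Young's inequality gives, for every $\nu>0$,
\[
m(y)\le m(x)+\tau|x-y|^{1-\gamma}\le C(\nu,\gamma)\,m(x)+\nu|x-y| .
\]
Hence for every $\mu>0$ such meshes are $(\Lambda,\mu)$-graded, with $\Lambda$ independent of $\tau$.

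For a $(\Lambda,\mu)$-graded mesh and $x\in\overline\Omega$ we put
\[
h(x)=\max_{T\in\T}\big(h_T-\mu\dist(x,T)\big),\qquad \rho(x)=\delta(x)+h(x).
\]
The function $h$ is $\mu$-Lipschitz, $h\le1$, and
\begin{equation}\label{E:h}
h_T\le h(x)\le\Lambda h_T\qquad\text{for }x\in T.
\end{equation}
In particular,
\begin{equation}\label{E:size}
h_T\le h(x)+\mu s\qquad\text{whenever $T$ meets }B(x,s).
\end{equation}

We set $K_0=100C_1$ and always assume that $\mu\le1/K_0$. The bound on $\mu$ will be lowered finitely many times, each time to a structural number. Consequently we may use that $h\approx h(x)$ on $B(x,Ch(x))$ for the structural constants $C$ that occur. It is important that $\Lambda$ never enters these choices.

\subsection{Nontangential cones and related functions}
For $\xi\in\pO$ let $\Gamma(\xi)=\{x\in\Omega:|x-\xi|<10\delta(x)\}$, and define
\[
Nv(\xi)=\sup_{\Gamma(\xi)}|v|,\qquad Sv(\xi)=\Big(\int_{\Gamma(\xi)}|\nabla v|^2\delta^{2-n}dx\Big)^{1/2}.
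\]
Each $x\in\Omega$ belongs to $\Gamma(\xi)$ for a set of $\xi$ of measure comparable to $\delta(x)^{n-1}$. Hence $\|Sv\|_2^2\approx\int_\Omega\delta|\nabla v|^2$, and $\|Nv\|_\infty=\sup_\Omega|v|$ for continuous $v$. We shall also use the Carleson embedding inequality in the form
\begin{equation}\label{E:box}
\int_{\Omega\cap B(\xi,r)}|v|^s\,dx\lesssim r\int_{\Delta(\xi,Cr)}(Nv)^s\,d\sigma,\qquad s=1,2 .
\end{equation}
The Hardy--Littlewood maximal operator on $\pO$ is denoted by $M$. Finally, we set
\[
\M v(\xi)=\sup_{r\ge h(\xi)}r^{-n}\int_{\Omega\cap B(\xi,r)}|v|\,dx .
\]

\subsection{Harmonic functions}
Let $\Phi$ be the fundamental solution of $-\Delta$. In the following classical results the constants depend only on $n,L,r_0$ and $p$.

\begin{itemize}
\item[(H1)] If $H\in H^1(\Omega)$ is harmonic, then $\|NH\|_2\lesssim\|H\|_2$ \cite{D1,D2}.
\item[(H2)] If $H$ is harmonic, then $\|SH\|_p\lesssim\|NH\|_p$ for $1<p<\infty$ \cite{D3}.
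\item[(H3)] The single layer potential $H=\Phi*(f\sigma)$ satisfies $\|N(\nabla H)\|_p\lesssim\|f\|_p$ for $1<p<\infty$ \cite{CMM,Ve}.
\item[(H4)] Let $H\in H^1(\Omega)$ be harmonic. If its trace is in $W^{1,2}(\pO)$, or if its weak normal derivative is in $L^2(\pO)$, then $|H|_1\approx\|N(\nabla H)\|_2\approx\|\partial_\nu H\|_2$ \cite{JK,Ve,MT}.
\end{itemize}

\section{The Main Results}

\begin{theorem}\label{T:Main}
There is a structural $\mu_0>0$ with the following property. Let $\T$ be $(\Lambda,\mu)$-graded, with $\mu\le\mu_0$ and any $\Lambda\ge1$. Let $u\in V$ be discrete harmonic with trace $g$. Then
\begin{equation}\label{E:main}
\|Nu\|_p\le C\|g\|_p\quad\text{for }2\le p\le\infty,\qquad \|Su\|_2\le C\|g\|_2,
\end{equation}
where $C=C(n,k,\kappa,L,r_0,\Lambda)$. In particular, $\max_{\overline\Omega}|u|\le C\max_{\pO}|u|$.
\end{theorem}

The theorem can be restated in terms of the discrete harmonic measure. This is the family of real numbers $w^x_z$ such that $u(x)=\sum_zw^x_z\,u(z)$ for all discrete harmonic $u$, the sum being over the boundary nodes.

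\begin{corollary}\label{C:measure}
Under the assumptions of Theorem \ref{T:Main}, for every $x\in\Omega$,
\[
\sum_z|w^x_z|\le C,\qquad \sum_zh_z^{1-n}(w_z^x)^2\le C\delta(x)^{1-n}.
\]
\end{corollary}

Our second theorem replaces the Rellich identity.

\begin{theorem}\label{T:Rellich}
Under the assumptions of Theorem \ref{T:Main}, every $g\in V_\partial$ satisfies
\[
C^{-1}|g|_1\le\|Dg\|_2\le C|g|_1 .
\]
\end{theorem}

The range of $p$ in Theorem \ref{T:Main} is sharp. Given $1<p<2$, take a polygon with an interior angle $\beta<2\pi$ such that $(1-\pi/\beta)p'>1$. Its Poisson kernel behaves like $r^{\pi/\beta-1}$ at distance $r$ from that vertex, so it is not in $L^{p'}$. Suppose that \eqref{E:main} held for this $p$ under uniform refinement. For fixed piecewise linear data $g$, the discrete solutions converge in $H^1(\Omega)$ to the harmonic extension of $g$. The mean of this extension over a fixed interior ball would then be bounded by $C\|g\|_p$. Such data are dense in $L^p(\pO)$, so the kernel would belong to $L^{p'}$.

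\medskip
\noindent{\it Proof of Theorem \ref{T:Main}.} The square function estimate is contained in Corollary \ref{C:square}. The cases $p=2$ and $p=\infty$ of the nontangential estimate are Lemmas \ref{L:N} and \ref{L:infty}. Now map $f\in L^p(\pO)$ to the restrictions to the cones of the discrete harmonic extension of $\Pi f$. This linear operator is bounded from $L^p(\pO)$ to $L^p(\pO;L^\infty)$ for $p=2$ and $p=\infty$. The Riesz--Thorin theorem gives the intermediate exponents, and $\Pi g=g$ for $g\in V_\partial$. \qed

\medskip
\noindent{\it Proof of Corollary \ref{C:measure}.} By Theorem \ref{T:Main} and \eqref{E:nodal},
\[
|u(x)|\lesssim_\Lambda\max_z|u(z)|,\qquad \delta(x)^{n-1}u(x)^2\lesssim\|Nu\|_2^2\lesssim_\Lambda\sum_zh_z^{n-1}u(z)^2 .
\]
The boundary nodal values are arbitrary, so both claims follow by duality. \qed

\medskip
\noindent{\it Proof of Theorem \ref{T:Rellich}.} The upper bound is Lemma \ref{L:Rellich}(a). For $q\in V_\partial$ of mean zero, set
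\begin{equation}\label{E:star}
\|q\|_*=\sup\{\langle q,\psi\rangle:\psi\in V_\partial,\ |\psi|_1\le1\}.
\end{equation}
Given $g$, finite dimensional duality provides such a $q$ with $\|q\|_*\le1$ and $\langle q,g\rangle=|g|_1$. Write $q=Df$, where $f\in V_\partial$ has mean zero. Lemma \ref{L:Rellich}(b) gives $\|f\|_2\lesssim_\Lambda1$. Hence $|g|_1=\langle f,Dg\rangle\lesssim_\Lambda\|Dg\|_2$. \qed

\section{Basic results and local estimates}

We begin with a Caccioppoli inequality, a variant of the local energy estimate of Nitsche and Schatz \cite{NS}.

\begin{lemma}\label{L:Cacc}
Let $v\in V$. Let $\chi\ge0$ be Lipschitz on $\overline\Omega$, with Lipschitz constant $\ell_T$ on $T$. Then
\[
\int_\Omega\chi^2|\nabla v|^2\le2\int_\Omega\nabla v\cdot\nabla J(\chi^2v)+C\sum_T\ell_T^2\int_Tv^2,
\]
with $C$ depending only on $n,k,\kappa$. The first term on the right vanishes if $v$ is discrete harmonic and $\chi v=0$ on $\pO$.
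\end{lemma}

\begin{proof}
Fix $T$ and let $c=\max_T\chi$. On $T$ we have $J(\chi^2v)=c^2v+J((\chi^2-c^2)v)$. The nodal values of the last term are at most $2c\ell_Th_T\max_T|v|$ in absolute value. Its gradient therefore has $L^2(T)$ norm at most $Cc\ell_T\|v\|_{L^2(T)}$. It follows that
\[
\int_T\nabla v\cdot\nabla J(\chi^2v)\ge\frac{c^2}2\int_T|\nabla v|^2-C\ell_T^2\int_Tv^2 .
\]
Summing over $T$ proves the inequality. In the last situation $J(\chi^2v)\in V_0$.
\end{proof}

The next lemma gives H\"older decay down to the scale $h$.

\begin{lemma}\label{L:decay}
Let $\mu$ be sufficiently small and let $u$ be discrete harmonic. Consider either of the following cases.
\begin{itemize}
\item[(a)] $B(x,R)\subset\Omega$, and $Q(s)=s^{-n}\inf_c\int_{B(x,s)}|u-c|^2$.
\item[(b)] $x\in\pO$, $R\le r_0$, $u=0$ on $\Delta(x,R)$, and $Q(s)=s^{-n}\int_{\Omega\cap B(x,s)}u^2$.
\end{itemize}
Then $Q(r)\lesssim(r/R)^{2\alpha}Q(R)$ for $h(x)\le r\le R$, where $\alpha>0$ is structural.
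\end{lemma}

\begin{proof}
We claim that there are structural $\theta,\eta\in(0,1/4)$ such that, for $s\le R$,
\begin{equation}\label{E:step}
Q(\theta s)\le\tfrac14Q(s)\quad\text{if every simplex meeting $B(x,s)$ has diameter at most }\eta s .
\end{equation}
Suppose that for some $\theta$ no $\eta$ works. After a rigid motion and rescaling we obtain counterexamples $u_j$ with $x=0$, $s=1$, $Q(1)=1$ and $\eta_j\to0$. In case (a) we subtract the mean over $B(0,1)$. In case (b) we extend $u_j$ by zero below the graph.

By Lemma \ref{L:Cacc}, the $u_j$ are bounded in $H^1(B(0,1/2))$. A subsequence converges, weakly in $H^1$ and strongly in $L^2$, to a function $v$ with $\|v\|_{L^2(B(0,1/2))}\le1$. In case (b) we may also assume that the graphs converge uniformly to an $L$-Lipschitz graph through the origin. Then $v=0$ below that graph.

Let $\varphi$ be smooth with compact support in $B(0,1/2)$ and, in case (b), above the limit graph. For large $j$ its Lagrange interpolant is an admissible test function for $u_j$, and these interpolants converge to $\varphi$ in $H^1$. Thus $v$ is harmonic in the ball, or in the part of the ball above the graph. Interior or boundary H\"older continuity now bounds the quantity $Q(\theta)$ of $v$ by $C\theta^{2\beta}$, with $C$ and $\beta>0$ depending only on $n$ and $L$. If $C\theta^{2\beta}<1/4$, this contradicts the $L^2$ convergence. This proves \eqref{E:step}.

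Assume that $\mu\le\eta/2$. By \eqref{E:size}, the hypothesis of \eqref{E:step} holds for all $s\ge2h(x)/\eta$, so we may iterate down to that radius. The remaining radii cost a structural factor, since $Q(r)\le(s/r)^nQ(s)$ for $r\le s$.
\end{proof}

\begin{lemma}\label{L:mean}
If $\mu$ is sufficiently small and $u$ is discrete harmonic, then $Nu\lesssim_\Lambda\M u$ on $\pO$.
\end{lemma}

\begin{proof}
Let $x\in T$ and $0<r\le h(x)$. By \eqref{E:h}, $T$ contains a homothetic copy of itself of diameter $r/\Lambda$ that contains $x$. Equivalence of norms on this copy gives
\begin{equation}\label{E:inv}
|u(x)|\lesssim_\Lambda r^{-n}\int_{\Omega\cap B(x,r)}|u|,\qquad 0<r\le h(x).
\end{equation}
Next let $B(y,s)\subset\Omega$ with $s\ge h(y)$. We sum the differences of the means of $u$ over concentric dyadic balls, using Lemma \ref{L:decay}(a), and obtain $\fint_{B(y,h(y))}u^2\lesssim\fint_{B(y,s)}u^2$. Together with \eqref{E:inv} this yields
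\begin{equation}\label{E:L2mean}
u(y)^2\lesssim_\Lambda\fint_{B(y,s)}u^2\qquad\text{for every ball }B(y,s)\subset\Omega .
\end{equation}

The exponent is lowered in the usual way. Let $B=B(x,r)\subset\Omega$ and suppose that $\Theta=\max_{y\in\overline B}(r-|y-x|)^n|u(y)|$ is positive. Take a maximum point $y$ and put $s=(r-|y-x|)/2$. Then $|u|\le\Theta s^{-n}$ on $B(y,s)$, so \eqref{E:L2mean} gives
\[
\Theta^2(2s)^{-2n}\lesssim_\Lambda\Theta s^{-2n}\int_B|u| .
\]
Hence $|u(x)|\lesssim_\Lambda\fint_B|u|$.

We have shown that the inequality in \eqref{E:inv} holds with $r=\max\{\delta(x),h(x)\}$. If $x\in\Gamma(\xi)$, then $B(x,r)\subset B(\xi,11r)$ and $11r\ge h(\xi)$. The lemma follows.
\end{proof}

\section{An estimate of the square function}

In the rest of the paper $u$ is discrete harmonic with trace $g$, and $\mu$ is sufficiently small. We set
\[
F=h|\nabla u|,\qquad E=\int_\Omega\rho\,|\nabla u|^2,\qquad Z=\int_\Omega\frac{F^2}{\rho}.
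\]
The quantity $E$ dominates $\|Su\|_2^2$. The smaller quantity $Z$ will measure the failure of $u$ to be harmonic.

Let $x_T$ be the barycentre of $T$, and put $\rho_T=\rho(x_T)$ and $\Delta_T=\pO\cap B(x_T,2\rho_T)$. Then $\rho\approx\rho_T$ on $\omega_T$, and $\sigma(\Delta_T)\approx\rho_T^{n-1}$. For a subfamily $\U\subset\T$ define
\[
A_\U(\xi)=\Big(\sum_{T\in\U,\ \xi\in\Delta_T}\rho_T^{-n}\int_TF^2\Big)^{1/2},\qquad
R_\U(\varphi)=\sum_{T\in\U}\int_T\nabla u\cdot\nabla(\varphi-I\varphi).
\]
We omit the subscript when $\U=\T$, and write $R_T$ when $\U=\{T\}$. Observe that $\|A\|_2^2\approx Z$. By \eqref{E:DtN}, for all $\varphi\in H^1(\Omega)$,
\begin{equation}\label{E:Green}
\int_\Omega\nabla u\cdot\nabla\varphi=\langle Dg,\Pi\varphi\rangle+R(\varphi).
\end{equation}

The following bilinear estimate is the key step.

\begin{lemma}\label{L:bil}
Let $q\in\{3/2,2\}$ and let $\varphi\in H^1(\Omega)$ be harmonic. Then
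\[
|R_\U(\varphi)|\lesssim\|A_\U\|_q\,\|N(\nabla\varphi)\|_{q'} .
\]
\end{lemma}

\begin{proof}
Call $T$ \emph{inner} if $\delta(x_T)\ge K_0h(x_T)$, and \emph{outer} otherwise. Put
\[
m_T=\|\nabla^2\varphi\|_{L^2(\omega_T)}\ \text{ for inner }T,\qquad
m_T=\rho_T^{-1}\|\nabla\varphi\|_{L^2(\omega_T)}\ \text{ for outer }T .
\]
We have $h_T\le h$ on every simplex, and $h\approx\rho_T$ on outer ones. In both cases \eqref{E:SZ} therefore gives $|R_T(\varphi)|\lesssim\|F\|_{L^2(T)}m_T$. We insert the factor $\rho_T^{1-n}\sigma(\Delta_T)\approx1$ and use the Cauchy--Schwarz inequality to get
\[
|R_\U(\varphi)|\lesssim\int_{\pO}A_\U\,Y\,d\sigma,\qquad Y(\xi)^2=\sum_{T:\ \xi\in\Delta_T}\rho_T^{2-n}m_T^2 .
\]

Let $\xi\in\Delta_T$. If $T$ is inner, then $\omega_T\subset\Gamma(\xi)$ and $\delta\approx\rho_T$ on $\omega_T$. If $T$ is outer, then $\rho_T\approx h(\xi)$ and $\omega_T\subset B(\xi,Ch(\xi))$. Using \eqref{E:box} for the outer simplices, we find that
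\[
Y(\xi)^2\lesssim S(\nabla\varphi)(\xi)^2+h(\xi)^{1-n}\int_{\Delta(\xi,C'h(\xi))}N(\nabla\varphi)^2\,d\sigma .
\]
Since $h\approx h(\xi)$ on $\Delta(\xi,C'h(\xi))$, the averaging operator on the right is bounded on $L^1(\pO)$ and on $L^\infty(\pO)$. It is thus bounded on $L^{q'/2}(\pO)$. By (H2), $\|Y\|_{q'}\lesssim\|N(\nabla\varphi)\|_{q'}$, and H\"older's inequality finishes the proof.
\end{proof}

By restriction of test functions to $\Omega$, each $R_\U$ is a compactly supported element of $H^{-1}(\R^n)$. Its Newtonian potential
\[
P_\U=\Phi*R_\U
\]
belongs to $H^1_{\rm loc}(\R^n)$. By \eqref{E:Green}, $-\Delta u=R=-\Delta P$ in $\Omega$. Hence
\begin{equation}\label{E:split}
u=H+P,\qquad\text{where }H\in H^1(\Omega)\text{ is harmonic}.
\end{equation}

\begin{lemma}\label{L:pot}
For $q\in\{3/2,2\}$ and $\U\subset\T$ we have
\begin{align}
\|P_\U\|_{L^q(\R^n)}^q&\lesssim\sum_{T\in\U}\int_TF^q,\label{E:P1}\\
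|\nabla P_T(x)|&\lesssim\dist(x,\omega_T)^{-n-1}\int_TF\qquad\text{for }x\notin\omega_T,\label{E:P2}\\
\|P_\U\|_q&\lesssim\|A_\U\|_q .\label{E:P3}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{E:SZ}, H\"older's inequality and equivalence of norms for $\nabla u|_T$,
\[
|R_T(\varphi)|\lesssim\|F\|_{L^s(T)}\|\nabla^2\varphi\|_{L^{s'}(\omega_T)},\qquad1\le s\le2 .
\]
Take $s=q$ and $\varphi=\Phi*f$ with $f\in C_c^\infty(\R^n)$. Then $\int P_\U f=R_\U(\varphi)$, and \eqref{E:P1} follows from the Calder\'on--Zygmund inequality. Taking $s=1$ and $\varphi=\partial_i\Phi(x-\cdot)$ gives \eqref{E:P2}.

Finally, let $f\in L^\infty(\pO)$. Both $f\sigma$ and $R_\U$ are compactly supported elements of $H^{-1}(\R^n)$, so $\langle P_\U,f\rangle=R_\U(\Phi*(f\sigma))$. By Lemma \ref{L:bil} and (H3), this is at most $C\|A_\U\|_q\|f\|_{q'}$ in absolute value. This proves \eqref{E:P3}.
\end{proof}

The trace of $H$ is $g-P$. From (H1), (H2) and \eqref{E:P3} we obtain
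\begin{equation}\label{E:Hest}
\|NH\|_2^2+\int_\Omega\delta|\nabla H|^2\lesssim\|g\|_2^2+Z .
\end{equation}
We now transfer the second of these bounds to $u$. The constant in the next lemma does not depend on $\Lambda$.

\begin{lemma}\label{L:E}
We have $E\lesssim\|g\|_2^2+Z$.
\end{lemma}

\begin{proof}
Let $\Omega'=\{x\in\Omega:\delta(x)\ge K_0h(x)\}$. Fix $x\in\Omega'$, and write $d=\delta(x)$ and $B=B(x,d/2)$. By \eqref{E:size}, the simplices meeting $B(x,3d/4)$ have diameter at most $d/50$. Lemma \ref{L:Cacc}, applied to $u-c$ with a cutoff supported in $B(x,d/4)$, gives
\[
\fint_{B(x,d/8)}|\nabla u|^2\lesssim d^{-2}\inf_c\fint_B|u-c|^2 .
\]

Let $\U$ consist of the simplices meeting $B(x,3d/4)$. They lie in $B(x,7d/8)$. If $T\notin\U$ and $y\in T$, then $|x-y|\ge3d/4$ and
\[
\diam\omega_T\le C_1h(y)\le(d+|x-y|)/100 .
\]
Hence $\dist(B,\omega_T)\ge|x-y|/4$. By \eqref{E:P2},
\[
\osc_B(P-P_\U)\lesssim\mathcal KF(x):=\rho(x)\int_\Omega\frac{F(y)\,dy}{(\rho(x)+|x-y|)^{n+1}} .
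\]
We use \eqref{E:P1} for $P_\U$ and Poincar\'e's inequality for $H$, and conclude that
\[
d\fint_{B(x,d/8)}|\nabla u|^2\lesssim d\fint_B|\nabla H|^2+\frac1d\fint_{B(x,7d/8)}F^2+\frac{\mathcal KF(x)^2}{d}.
\]

Now integrate over $x\in\Omega'$. If $\delta(y)\ge4K_0h(y)$, then every $x\in B(y,\delta(y)/10)$ belongs to $\Omega'$ and satisfies $y\in B(x,\delta(x)/8)$. On the remaining set $\{\delta<4K_0h\}$ we have $\rho\approx h^2/\rho$. Therefore
\begin{equation}\label{E:E1}
E\lesssim\int_\Omega\delta|\nabla H|^2+Z+\int_\Omega\frac{(\mathcal KF)^2}{\rho}.
\end{equation}

The last term is handled by Schur's test. Since $\int_{\Omega\cap B(x,r)}\delta^{-1/2}\lesssim r^{n-1/2}$, a dyadic decomposition gives
\begin{equation}\label{E:Schur}
\int_\Omega\frac{\rho(y)^{-1/2}\,dy}{(\rho(x)+|x-y|)^{n+1}}\lesssim\rho(x)^{-3/2}.
\end{equation}
By the Cauchy--Schwarz inequality,
\[
\frac{\mathcal KF(x)^2}{\rho(x)}\lesssim\rho(x)^{-1/2}\int_\Omega\frac{\rho(y)^{1/2}F(y)^2\,dy}{(\rho(x)+|x-y|)^{n+1}} .
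\]
As $\rho$ is Lipschitz, $\rho(x)+|x-y|\approx\rho(y)+|x-y|$. We integrate in $x$ and apply \eqref{E:Schur} with the variables exchanged. This bounds the last term of \eqref{E:E1} by $CZ$. The lemma follows from \eqref{E:Hest}.
\end{proof}

Next we show that $Z$ is small, apart from a boundary term that involves $Dg$.

\begin{lemma}\label{L:Z}
For each $\varepsilon>0$ there are $\mu_\varepsilon>0$ and $C_\varepsilon$, depending only on $\varepsilon$ and the structural parameters, with the following property. If $\mu\le\mu_\varepsilon$, then there is $\psi\in V_\partial$ such that $|\psi(z)|\le C_\varepsilon h(z)|g(z)|$ at the boundary nodes and
\[
Z\le\varepsilon\|g\|_2^2+|\langle Dg,\psi\rangle| .
\]
\end{lemma}

\begin{proof}
Let $K\ge4$ be chosen below. Let $\eta=c/K$, where $c$ is a small structural constant, and assume that $\mu\le\eta/2$.

Suppose first that $h>\eta$ at some point. Since $\diam\Omega=1$, we have $h\ge\eta/2$ everywhere. Moreover $Z\le\int_\Omega|\nabla u|^2=\langle Dg,g\rangle$, so we may take $\psi=g$.

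Assume from now on that $h\le\eta$. We apply Lemma \ref{L:Cacc} to $u$ and
\[
\chi=h^{1/2}\min\Big\{1,\Big(2-\frac{\delta}{Kh}\Big)_+\Big\}.
\]
The simplices on which $\chi\not\equiv0$ lie in $\{\delta\le4Kh\}$. On them $|\nabla\chi|\lesssim(\mu+K^{-1})h^{-1/2}\lesssim K^{-1}h^{-1/2}$. The trace $\psi_0$ of $J(\chi^2u)$ has nodal values $h(z)g(z)$. By \eqref{E:DtN},
\begin{equation}\label{E:layer1}
\int_{\{\delta\le Kh\}}h|\nabla u|^2\le2|\langle Dg,\psi_0\rangle|+\frac C{K^2}\int_{\{\delta\le4Kh\}}\frac{u^2}h .
\end{equation}

To estimate the last integral, take $\xi\in\pO$ and $r=10Kh(\xi)$. If $c$ is small, then the structural multiples $B(\xi,Cr)$ used below lie in one graph chart, and $h\approx h(\xi)$ on them. Let $t$ denote the height above the graph. Along a vertical segment we have $\rho\approx t+h(\xi)$, and
\[
u(t)^2\le2u(0)^2+2\int_0^{Cr}\frac{ds}{s+h(\xi)}\int_0^{Cr}(s+h(\xi))\,|\partial_su|^2\,ds
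\]
for $0\le t\le Cr$. Integration gives
\[
\frac1{h(\xi)}\int_{\Omega\cap B(\xi,r)}u^2\lesssim K\int_{\Delta(\xi,Cr)}g^2\,d\sigma+K\log K\int_{\Omega\cap B(\xi,Cr)}\rho|\nabla u|^2 .
\]
Because $h$ varies slowly, the layer $\{\delta\le4Kh\}$ can be covered by such balls $B(\xi,r)$ in such a way that the balls $B(\xi,Cr)$ have bounded overlap. Thus
\begin{equation}\label{E:layer2}
\int_{\{\delta\le4Kh\}}\frac{u^2}h\lesssim K\log K\,\big(\|g\|_2^2+E\big).
\end{equation}

We have $h^2/\rho\le h$ everywhere, and $h^2/\rho\le K^{-2}\rho$ where $\delta>Kh$. Combining \eqref{E:layer1}, \eqref{E:layer2} and Lemma \ref{L:E}, we obtain
\[
Z\le2|\langle Dg,\psi_0\rangle|+C_2\frac{\log K}{K}\big(\|g\|_2^2+Z\big),
\]
with $C_2$ structural. Choose $K$ so that $C_2K^{-1}\log K\le\frac12\min\{1,\varepsilon\}$. Since $Z$ is finite, it can be absorbed, and the lemma holds with $\psi=4\psi_0$.
\end{proof}

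\begin{corollary}\label{C:square}
We have $\|Su\|_2^2+E+Z\lesssim_\Lambda\|g\|_2^2$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{L:Z} with $\varepsilon=1$. Let $\widetilde\psi\in V$ be the extension of $\psi$ that vanishes at all interior nodes. It is supported in simplices touching $\pO$, where $\rho\le2h$. By \eqref{E:DtN},
\[
|\langle Dg,\psi\rangle|\lesssim Z^{1/2}\Big(\int_\Omega\frac{|\nabla\widetilde\psi|^2}h\Big)^{1/2}.
\]
By \eqref{E:h} and \eqref{E:nodal},
\[
\int_\Omega\frac{|\nabla\widetilde\psi|^2}h\lesssim\sum_zh_z^{n-2}h(z)g(z)^2\lesssim\Lambda\|g\|_2^2 .
\]
Hence $Z\le\|g\|_2^2+C\Lambda^{1/2}Z^{1/2}\|g\|_2$, and so $Z\lesssim_\Lambda\|g\|_2^2$. Lemma \ref{L:E} gives the remaining bounds.
\end{proof}

\section{An estimate of the nontangential maximal function}

In view of Lemma \ref{L:mean} and \eqref{E:split}, it remains to control $\M P$. We do so by an inequality of Cotlar type.

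\begin{lemma}\label{L:N}
We have $\|Nu\|_2\lesssim_\Lambda\|g\|_2$.
\end{lemma}

\begin{proof}
Let $q=3/2$ and $G=\big(M(A^q)\big)^{1/q}$. Since $q<2$, we have $\|G\|_2\lesssim\|A\|_2\approx Z^{1/2}$. We first show that
\begin{equation}\label{E:FG}
s^{-n}\int_{\Omega\cap B(\xi,s)}F^q\lesssim G(\xi)^q\qquad\text{for }\xi\in\pO,\ s\ge h(\xi).
\end{equation}
The simplices meeting $B(\xi,s)$ satisfy $\rho_T\lesssim s$ and $\Delta_T\subset\Delta(\xi,Cs)$. For each of them, H\"older's inequality gives
\[
\int_TF^q\le|T|^{1/4}\Big(\int_TF^2\Big)^{3/4}\approx\sigma(\Delta_T)\Big(\rho_T^{-n}\int_TF^2\Big)^{3/4}\big(\rho_T^{4-n}|T|\big)^{1/4}.
\]
We sum over these simplices and use H\"older's inequality again:
\[
\int_{\Omega\cap B(\xi,s)}F^q\lesssim\int_{\Delta(\xi,Cs)}A(\zeta)^q\Big(\sum_{T:\ \zeta\in\Delta_T,\ \rho_T\lesssim s}\rho_T^{4-n}|T|\Big)^{1/4}d\sigma(\zeta).
\]
The simplices with $\zeta\in\Delta_T$ and $\rho_T\approx2^{-j}$ lie in $B(\zeta,C2^{-j})$. The inner sum is therefore at most $Cs^4$, and \eqref{E:FG} follows.

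Now fix $\xi\in\pO$ and $h(\xi)\le r\le2$. Larger radii do not affect the supremum defining $\M$. Put $B=B(\xi,r)$, and let $\U$ consist of the simplices meeting $B(\xi,K_0r)$. They lie in $B(\xi,Cr)$, and $A_\U\le A\mathbf 1_{\Delta(\xi,Cr)}$. By \eqref{E:P1}, \eqref{E:FG} and \eqref{E:P3},
\begin{equation}\label{E:near}
\fint_B|P_\U|\,dx+\fint_{\Delta(\xi,r)}|P_\U|\,d\sigma\lesssim G(\xi).
\end{equation}

If $T\notin\U$ and $y\in T$, then $|y-\xi|\ge K_0r$ and $\diam\omega_T\le C_1h(y)\le|y-\xi|/50$. Hence $\dist(B,\omega_T)\ge|y-\xi|/2$. By \eqref{E:P2}, and by \eqref{E:FG} on dyadic annuli,
\[
\osc_B(P-P_\U)\lesssim r\int_{\Omega\setminus B}\frac{F(y)\,dy}{|y-\xi|^{n+1}}\lesssim G(\xi).
\]
We compare $P-P_\U$ on $B$ with its mean over $\Delta(\xi,r)$ and use \eqref{E:near}. This gives $\fint_B|P|\lesssim\fint_{\Delta(\xi,r)}|P|\,d\sigma+G(\xi)$, and so
\[
\M P\lesssim M(P|_{\pO})+G .
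\]

Also $\M H\lesssim M(NH)$ by \eqref{E:box}. From \eqref{E:P3} and \eqref{E:Hest} we conclude that $\|\M u\|_2\lesssim\|g\|_2+Z^{1/2}$. Lemma \ref{L:mean} and Corollary \ref{C:square} complete the proof.
\end{proof}

\section{Bounded data and the Rellich estimate}

The $L^2$ estimate controls the effect of nearby boundary data, and Lemma \ref{L:decay} makes the effect of the remaining data small.

\begin{lemma}\label{L:infty}
We have $\|Nu\|_\infty\lesssim_\Lambda\|g\|_\infty$.
\end{lemma}

\begin{proof}
We may assume that $\|g\|_\infty=1$. Write
\[
m(v;\xi,r)=\Big(r^{-n}\int_{\Omega\cap B(\xi,r)}v^2\Big)^{1/2},\qquad m_*=\sup_{\xi\in\pO,\ r\ge h(\xi)}m(u;\xi,r).
\]
The number $m_*$ is finite because $u$ is bounded. By Lemma \ref{L:mean} it suffices to prove that $m_*\lesssim_\Lambda1$. For every discrete harmonic $v$ and every $r>0$, \eqref{E:box} and Lemma \ref{L:N} give
\begin{equation}\label{E:m}
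m(v;\xi,r)\lesssim_\Lambda r^{(1-n)/2}\|v\|_2 .
\end{equation}

Let $\Theta>1$ be a structural constant to be chosen. Fix $\xi\in\pO$ and $r\ge h(\xi)$, and put $R=\Theta r$. If $R>r_0$, then \eqref{E:m} shows that $m(u;\xi,r)\lesssim_\Lambda1$.

Suppose that $R\le r_0$. Let $g_1\in V_\partial$ agree with $g$ at the nodes of the boundary faces meeting $B(\xi,R)$, and vanish at the other nodes. Then $\|g_1\|_\infty\lesssim1$, and $g_1$ is supported in $\Delta(\xi,CR)$ by \eqref{E:size}. Its discrete harmonic extension $u_1$ satisfies, by \eqref{E:m},
\[
m(u_1;\xi,r)+m(u_1;\xi,R)\lesssim_\Lambda\Theta^{(n-1)/2}.
\]
The function $u-u_1$ vanishes on $\Delta(\xi,R)$. Hence Lemma \ref{L:decay}(b) yields
\[
m(u-u_1;\xi,r)\le C_3\Theta^{-\alpha}\big(m_*+m(u_1;\xi,R)\big),
\]
with $C_3$ structural. Choose $\Theta$ so that $C_3\Theta^{-\alpha}\le1/2$. In both cases $m(u;\xi,r)\le m_*/2+C(\Lambda)$, and taking the supremum gives $m_*\le2C(\Lambda)$.
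\end{proof}

It remains to prove the two estimates used for Theorem \ref{T:Rellich}. The norm $\|\cdot\|_*$ was defined in \eqref{E:star}.

\begin{lemma}\label{L:Rellich}
\begin{itemize}
\item[(a)] For all $f\in V_\partial$ we have $\|Df\|_2\lesssim_\Lambda|f|_1$.
\item[(b)] If $g\in V_\partial$ has mean zero, then $\|g\|_2\lesssim_\Lambda\|Dg\|_*$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $g\in V_\partial$, and let $u$, $R$ and $Z$ be associated with $g$ as before. Let $\varphi$ be a harmonic function as in (H4). By \eqref{E:Green} and Lemma \ref{L:bil},
\begin{equation}\label{E:pair}
\big|\langle g,\partial_\nu\varphi\rangle-\langle Dg,\Pi\varphi\rangle\big|=|R(\varphi)|\lesssim Z^{1/2}\|N(\nabla\varphi)\|_2 .
\end{equation}

For (a), let $\varphi$ be the harmonic extension of $f$, so that $\Pi\varphi=f$. By \eqref{E:pair}, (H4) and Corollary \ref{C:square},
\[
|\langle g,Df\rangle|=|\langle Dg,f\rangle|\lesssim_\Lambda\|g\|_2|f|_1 .
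\]
The choice $g=Df$ proves (a).

For (b), normalize so that $\|g\|_2=1$, and let $\varphi$ be harmonic with $\partial_\nu\varphi=g$. By (H4), $\|N(\nabla\varphi)\|_2\lesssim1$ and $|\Pi\varphi|_1\lesssim|\varphi|_1\lesssim1$. Thus \eqref{E:pair} gives
\[
1\le C_4\big(\|Dg\|_*+Z^{1/2}\big),
\]
with $C_4$ structural. Apply Lemma \ref{L:Z} with the structural value $\varepsilon=(2C_4)^{-2}$. The function $\psi$ in that lemma satisfies $|\psi|_1\lesssim\Lambda\|g\|_2$, by \eqref{E:nodal} and \eqref{E:h}. Hence $Z\le\varepsilon+C\Lambda\|Dg\|_*$, and
\[
\tfrac12\le C_4\Big(\|Dg\|_*+\big(C\Lambda\|Dg\|_*\big)^{1/2}\Big).
\]
It follows that $1\lesssim_\Lambda\|Dg\|_*$, which is (b).
\end{proof}

\end{document}
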